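\documentclass[12pt]{article}
\usepackage{times,amsmath,amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_l}
\newcommand{\Fl}{\overline{\mathbb{F}}_l}
\newcommand{\cA}{{\cal A}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cQ}{{\cal Q}}
\newcommand{\cV}{{\cal V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Perv}{Perv}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}
\newcommand{\head}[1]{\par\bigskip\noindent{\it #1.}}
\newcommand{\stmt}[2]{\par\bigskip\noindent{\bf #1.} {\it #2}\par\medskip}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\eop}{$\quad\square$\par}

\begin{document}
\title{The Tannakian Groupoid of an abelian Variety}
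\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Throughout, $k$ is an algebraically closed field of any characteristic, $l$ is a prime
invertible in $k$, and the coefficient field $\Lambda$ is $\Ql$ or $\Fl$. We fix an abelian
variety $X$ of dimension $g$ over $k$ and give a Tannakian description of the entire category
$D^b_c(X,\Lambda)$ with its convolution product. No sheaf is assumed to be mixed, semisimple or
of geometric origin, and no objects are divided out.

\head{Notations} Put $\cD=D^b_c(X,\Lambda)$. Functors on complexes are derived, and Tate
twists are dropped. Convolution along the group law makes $\cD$ a rigid tensor category. Its
unit is the skyscraper sheaf $\delta_0$, and the dual $K^\vee$ is the pullback under $-id_X$ of
the Verdier dual of $K$ \cite{KW}. We regard $\cD$ as a stable $\infty$-category, in order to
form $\Ind\cD$. The perverse $t$-structure extends to $\Ind \cD$ compatibly with filtered
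colimits, and an object of its heart is the union of its subobjects in $\Perv(X)$. A perverse
sheaf is {\it negligible} if its Euler characteristic is zero.

\head{Characters} Write $\pi_1(X,0)=\pi_l\times\pi'$, where $\pi_l$ is the $l$-adic Tate module,
and put $R=\Lambda\otimes_{\Z_l}\Z_l[[\pi_l]]$. This is a regular noetherian domain, whose
maximal ideals have height $2g$ and residue field $\Lambda$. The character scheme $C=C(X)$ is a
disjoint union of copies of $\Spec R$, one for each continuous character
$\pi'\to\Lambda^\times$. Its closed points are the local systems $L$ of rank one on $X$. For
$x\in C$ we write $h(x)$ for the codimension and $\kappa(x)$ for the residue field.

Tensoring with the tautological character and taking cohomology defines the Fourier--Mellin
transform $F$. It is an exact symmetric monoidal functor from $(\cD,*)$ to perfect complexes on
$C$, and the fiber of $F(K)$ at $L$ is $R\Gamma(X,K\otimes L)$. See \cite{GL}, \cite{EK},
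\cite{RS} for the construction. Twisting by $L$ is a tensor autoequivalence of $\cD$, which
$F$ turns into a translation. A homomorphism $f:X\to Y$ induces $\hat f:C(Y)\to C(X)$. For the
quotient $q:X\to X/B$ by an abelian subvariety, $\hat q$ is a closed immersion. The projection
formula gives
\begin{equation}\label{funct}
F(f_*K)=\hat f^*F(K)\ ,\qquad F(q^!Q)=\hat q_*F(Q)\ .
\end{equation}
A {\it coset} is a translate of some $C(X/B)$ by a closed point. The support of $F(K)$ is
denoted $Z(K)$. We use the following theorem of Roy Choudhury and Shuddhodan
\cite[Theorem 1.4, Corollary 1.5]{RS}: for all $P\in\Perv(X)$ and all $i$
\begin{equation}\label{codim}
\mathrm{codim}\ \mathrm{supp}\ H^iF(P)\ \geq\ 2i\ .
\end{equation}
They state it on the neutral component, for coefficients $\mathbb{F}_l$ and $\Ql$. Twisting
and restriction of scalars give the form above. Earlier cases are in \cite{Schn}, \cite{BSS},
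\cite{EK}.

\head{Strict multipliers} Weissauer \cite{W1} calls a perverse sheaf a multiplier if convolution
with it preserves perversity modulo translation-invariant complexes. He shows that the
semisimple pure multipliers, taken modulo translation-invariant ones, form a super-Tannakian
category $\overline M(X)$. It is now known that all perverse sheaves, taken modulo the negligible
ones, form a Tannakian category. This is proved in \cite{KW} over $\mathbb{C}$ and in \cite{W2}
over finite fields, and in general it follows from (\ref{codim}) by the method of \cite{GL},
\cite{Kr}. For other commutative groups see \cite{FFK}. These results all concern a quotient
category, in which for instance every sheaf pulled back from a quotient of $X$ of smaller
dimension is zero. We return to the notion of a multiplier, but omit the quotient. The resulting
condition is property $\cal P$ of Katz \cite{Kat}.

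\stmt{Definition}{A perverse sheaf $V$ on $X$ is a strict multiplier if $V*P$ is perverse for
every perverse sheaf $P$. Strict multipliers form a full subcategory $\cV=\cV(X)$ of $\Perv(X)$.}

\noindent\underbar{Examples}: 1) Every $\delta_a$ with $a\in X(k)$ lies in $\cV$. 2) For any
perverse sheaf $P$, so does $j'_!j'^*j_*j^*P$, where $j,j'$ are the inclusions of the
complements of two general hyperplane sections. 3) For $g\geq2$ the multiplier attached in
\cite{W1} to a smooth ample divisor is not strict. These claims follow from Lemma 3 and the
proof of Lemma 4 below. Lemma 3 also shows that $F(V)$ is a vector bundle for $V\in\cV$.

\head{The groupoid} For a $\Lambda$-scheme $T$ let $\cG(T)$ be the set of triples
$(x,y,\alpha)$, where $x,y\in C(T)$ and $\alpha:x^*F\cong y^*F$ is an isomorphism of tensor
functors on $\cV$. Then $\cG=\cG(X)$ is a groupoid acting on $C$. Let $\Rep(\cG)$ be the exact
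tensor category of $\cG$-equivariant vector bundles on $C$.

\stmt{Theorem}{{\rm (a)} The groupoid $\cG$ is a scheme affine over $C\times_\Lambda C$, and both
projections to $C$ are flat and surjective. The functor $F$ induces an equivalence of exact
tensor categories $\cV(X)\cong\Rep(\cG)$.

{\rm (b)} This extends to an equivalence of triangulated tensor categories
$$\bigl(D^b_c(X,\Lambda),*\bigr)\ \cong\ \bigl(D^b(\Rep(\cG)),\otimes\bigr)\ ,$$
under which $F$ forgets the action. Perverse sheaves correspond to the complexes $M$ for which
$H^i(M)$ and $H^i(M^\vee)$ are supported in codimension $\geq 2i$ for all $i$.

{\rm (c)} Every point $x\in C$ lies in a smallest coset. Two points are in the same orbit if and
only if their smallest cosets agree. If the smallest coset of $x$ is a translate of $C(X/B)$,
the isotropy group of $x$ is the Tannaka group of $\Perv(X/B)$ modulo negligible objects, for a
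fiber functor over $\kappa(x)$.}

\stmt{Corollary}{The map $W\mapsto\{K\mid Z(K)\subseteq W\}$ is a bijection from the subsets of
$C$ that are unions of cosets to the thick tensor ideals of $(\cD,*)$.}

Thus the group of \cite{KW} and \cite{W2} is the isotropy group of the generic point of $C$.
Over $\mathbb{C}$, Schnell \cite{Schn} showed that the Fourier--Mukai transform of holonomic
$D$-modules is exact for a perverse coherent $t$-structure, that the supports are finite unions
of cosets, and that the image is stable under ordinary truncation. Lemmas 1, 10 and 11 are the
counterparts of his results. His transform is fully faithful, whereas $F$ is not, and $\cG$
records what $F$ loses. The main step in the proof is the flatness statement of Lemma 6. The
case $g=0$ is trivial, so assume $g>0$.

\head{Perverse exactness} The letter $S$ always denotes a finite nonempty union of components
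of $C$. Let $R_S$ be its coordinate ring and $D(S)$ the derived category of all $R_S$-modules.
Let $F_S:\Ind\cD\to D(S)$ be the colimit preserving extension of $F|_S$. The conditions
\begin{align*}
M\in{}^mD^{\leq0}&\iff M_x\in D^{\leq\lfloor h(x)/2\rfloor}\ \text{ for all }x\in S\ ,\\
M\in{}^mD^{\geq0}&\iff R\Gamma_x(M_x)\in D^{\geq\lfloor h(x)/2\rfloor}\ \text{ for all }x\in S
\end{align*}
define a $t$-structure on $D(S)$, whose truncations preserve perfect complexes \cite{Kas},
\cite{AB}, \cite{AJS}. It is compatible with localization, with filtered colimits and with
tensoring by vector bundles. In terms of the standard $t$-structure,
$$D^{\leq0}\subseteq{}^mD^{\leq0}\subseteq D^{\leq g}\ ,\qquad
D^{\geq g}\subseteq{}^mD^{\geq0}\subseteq D^{\geq0}\ .$$

\stmt{Lemma 1}{$F_S$ is $t$-exact from the perverse $t$-structure to this one. Moreover:

{\rm (i)} For $K\in\cD$ the set $Z(K)$ is the union of the $Z(P)$, where $P$ runs over the simple
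constituents of the perverse cohomology of $K$.

{\rm (ii)} If $P$ is perverse and $x$ is a generic point of $Z(P)$, then $h(x)=2d$ is even and
$F(P)_x$ is a module of finite length placed in degree $d$.

{\rm (iii)} If $K\in\Ind\cD$ and $H^iF_S(K)=0$ for $n<i\leq n+g$, then
$F_S({}^p\tau_{\leq n}K)=\tau_{\leq n}F_S(K)$.}

\pf For perverse $P$, both $F_S(P)$ and its dual $F_S(P^\vee)$ lie in ${}^mD^{\leq0}$ by
(\ref{codim}). By local duality $R\Gamma_x(F(P)_x)$ therefore lives in degrees
$\geq\lceil h(x)/2\rceil$. This gives $t$-exactness and (ii), and (i) follows by localizing. In
(iii) we have $\tau_{\leq n}F_S(K)\in{}^mD^{\leq n}$ and
$\tau_{>n}F_S(K)\in D^{>n+g}\subseteq{}^mD^{>n}$. \eop

\stmt{Lemma 2}{If $K\in\cD$ and $F(K)=0$, then $K=0$.}

\pf By Lemma 1(i) it suffices to show $F(P)\neq0$ for a simple perverse sheaf $P$.

Let first $\Lambda=\Fl$. Then $P$ has coefficients in a finite field $\Lambda_0$. On a smooth
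dense open subset $U$ of its support it is a shift of an absolutely irreducible local system,
trivialized by a connected Galois covering $U'\to U$. Spread these data out over a finitely
generated subring of $k$. After localizing this ring we may assume that $l$ is invertible, that
$U'$ has geometrically connected fibers, and that $P$ is universally locally acyclic
\cite[Th.\ finitude, 2.13]{SGA}. Pass to the fiber $(X_s,P_s)$ over a closed point $s$.

An absolutely irreducible representation has a nonzero character. By the Cebotarev theorem the
trace function of $P_s$ on $A=X_s(\mathbb{F})$ is therefore nonzero for some finite field
$\mathbb{F}$. The Lang isogeny $\lambda$ over $\mathbb{F}$ defines a local system
$\lambda_*\Lambda_0$ of free $\Lambda_0[A]$-modules of rank one. By the trace formula
\cite[Rapport, 4.10]{SGA}, the trace of Frobenius on
$R\Gamma(X_{\bar s},P_s\otimes\lambda_*\Lambda_0)$ is an element of $\Lambda_0[A]$ whose
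coefficients are the values of the trace function. So this complex is nonzero. Since
$\lambda_*\Lambda$ is an iterated extension of rank one local systems,
$R\Gamma(X_{\bar s},P_s\otimes L)\neq0$ for one of them. By properness $L$ extends over the
strict henselization of the base at $s$, and local acyclicity gives
$R\Gamma(X,P\otimes L)\neq0$.

Let now $\Lambda=\Ql$. Choose a model of $P$ over an $l$-adic integer ring $\cO$ whose reduction
is perverse \cite[Appendix A]{RS}. After enlarging $\cO$ and twisting, the transform of the
reduction is nonzero on the neutral component. Let $x$ be a generic point of its support there,
and let $M$ be the transform of the model, a perfect complex over $\cO[[\pi_l]]$. If $F(P)=0$,
the cohomology of $M_x\neq0$ is killed by a power of $l$. If $a\leq b$ are its extreme degrees,
the reduction of $M_x$ has cohomology in both degrees $a-1$ and $b$. This contradicts
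Lemma 1(ii). \eop

\medskip
Hence $F$ detects isomorphisms and membership in ${}^p\cD^{\leq0}$ and ${}^p\cD^{\geq0}$, and it
is faithful on $\Perv(X)$.

\stmt{Lemma 3}{For $K\in\cD$ the following are equivalent: {\rm (i)} $K\in\cV$; {\rm (ii)}
$H^i(X,K\otimes L)=0$ for all $i\neq0$ and all $L$ of rank one; {\rm (iii)} $F(K)$ is a vector
bundle in degree $0$.}

\pf Under (i) every power $K^{*n}$ is perverse, so $R\Gamma(X,K\otimes L)^{\otimes n}$ lives in
degrees $[-g,g]$ for all $n$. This forces (ii). Nakayama's lemma gives (iii) from (ii). Under
(iii), $F(K*P)=F(K)\otimes F(P)$ lies in ${}^mD^{\leq0}\cap{}^mD^{\geq0}$ for all perverse $P$,
so (i) holds. \eop

\medskip
So $\cV$ is a rigid tensor category, closed under extensions in $\Perv(X)$. A sequence
$0\to V'\to V\to V''\to0$ in $\cV$ is exact if and only if its transform is.

\head{Resolutions} We use hyperplane sections in the manner of Beilinson \cite{Be}. Let $P$ be
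perverse, $i:H\to X$ a general hyperplane section and $j$ the inclusion of its affine complement.
Then $i^*P[-2]\cong i^!P$. Indeed the universal hyperplane section is smooth over $X$, so the
corresponding statement holds for it by relative purity. Now apply generic base change
\cite[Th.\ finitude, 1.9]{SGA}, for $\Lambda=\Ql$ to the reduction of an integral model. It
follows that $P_H=i_*i^*P[-1]$ is perverse, with support of smaller dimension than that of $P$,
and there are exact sequences
\begin{equation}\label{hyper}
0\to P\to j_*j^*P\to P_H\to0\ ,\qquad 0\to P_H\to j_!j^*P\to P\to0\ .
\end{equation}
By Artin's vanishing theorem the closed fibers of $F(j_*j^*P)$ lie in $D^{\leq0}$, and those of
$F(j_!j^*P)$ lie in $D^{\geq0}$.

\stmt{Lemma 4}{The inclusion of $\cV$ extends to an equivalence $D^b(\cV)\cong\cD$ of
triangulated tensor categories.}

\pf Let $\cP$ consist of the perverse $P$ with $F(P)\in D^{\leq0}$. It is closed under extensions
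and under cokernels of monomorphisms. Iterating the first sequence of (\ref{hyper}) gives every
perverse sheaf a finite right resolution in $\cP$.

For $P\in\cP$ the first sequence shows $P_H\in\cP$, and then the second shows $j_!j^*P\in\cP$.
So $j_!j^*P\in\cV$ by Artin vanishing and Lemma 3. Iterating, $P$ has a finite left resolution
in $\cV$ with all syzygies in $\cP$. Also $\cV$ is closed under kernels of epimorphisms. By the
resolution theorem \cite[12.1]{Ke} the functors
$D^b(\cV)\to D^b(\cP)\to D^b(\Perv(X))$ are equivalences. By Beilinson's theorem \cite{Be}, so is
$D^b(\Perv(X))\to\cD$. The composite is the totalization of complexes in the tensor subcategory
$\cV$, so it is a tensor functor. \eop

\medskip
Thus every $K\in\cD$ is represented by a bounded complex $V^\bullet$ in $\cV$, and $F(K)$ by the
complex of vector bundles $F(V^\bullet)$. The next proof uses that the Lefschetz operator
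vanishes on Fourier--Mellin transforms, an idea taken from \cite{BSS} and \cite{EK}.

\stmt{Lemma 5}{For $K\in\cD$ there is a morphism $N\to K$ in $\cD$, surjective on $H^0F$, with
$F(N^\vee)\in D^{\leq0}$.}

\pf Represent $K$ by $V^\bullet$ and let $P$ be the perverse kernel of $V^0\to V^1$. By Lemma 1
the functor $H^0F$ is left exact on $\Perv(X)$, so $P\to K$ is surjective on $H^0F$. Put
$N=j_!j^*P$. Then $F(N^\vee)\in D^{\leq0}$, and it remains to show that the first map in
$$H^0F(P)\ \to\ H^0F(i_*i^*P)=H^2F(i_*i^!P)\ \to\ H^2F(P)$$
is zero. The second map is injective since $H^1F(j_*j^*P)=0$. The composite is the cup product
with the class $c\in H^2(X,\Z_l)$ of $H$. After twisting, it suffices to show that it vanishes
on the neutral component. There $H^\bullet F(P)$ arises by extension of scalars from
$$\varprojlim_n\ H^\bullet\bigl(X,[l^n]^*P_n\bigr)\ ,$$
where $P_n$ is the reduction modulo $l^n$ of an integral model of $P$ (for $\Lambda=\Fl$, a fixed
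model over a finite field). On the $n$-th term $c$ acts through $[l^n]^*c=l^{2n}c$, hence by
zero. \eop

\head{Flatness} Let $\Psi:D(S)\to\Ind\cD$ be the right adjoint of $F_S$. It preserves colimits
because $F_S$ preserves compact objects. Since $\cD$ is rigid, we have
\begin{equation}\label{proj}
\Psi(M)*K=\Psi(M\otimes F_S(K))\ ,\qquad R\Hom(\delta_0,\Psi(M))=M
\end{equation}
for all $M\in D(S)$ and $K\in\Ind\cD$. Put $\Omega=\Psi(R_S)$ and $\Gamma=F_S(\Omega)$.

\stmt{Lemma 6}{$\Gamma$ is a flat $R_S$-module in degree $0$, and $F_S\Psi$ is $t$-exact for the
standard $t$-structure of $D(S)$.}

\pf For $K\in\cD$, a morphism $K\to\Omega$ is the same as an element of $H^0F_S(K^\vee)$. By
Lemma 5 for $K^\vee$, it factors through an object $N^\vee$ with $F(N^\vee)\in D^{\leq0}$. Since
$\Omega$ is a filtered colimit of objects of $\cD$, we get $\Gamma\in D^{\leq0}$.

By Lemma 1 and adjunction, $\Psi$ maps ${}^mD^{\geq0}$ to ${}^p(\Ind\cD)^{\geq0}$. So the functor
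$\Omega*(-)=\Psi F_S$ preserves ${}^p(\Ind\cD)^{\geq0}$. Hence all powers $\Omega^{*n}$ lie
there, and
$$\Gamma^{\otimes n}=F_S(\Omega^{*n})\in D^{\geq0}\qquad\text{for all }n\geq 1\ .$$
In particular $\Gamma$ is a module. As $R_S$ has global dimension $2g$, the complex
$(\Gamma\otimes\kappa(x))^{\otimes n}$ of $\kappa(x)$-vector spaces lies in $D^{\geq-2g}$ for all
$n$ and all $x\in S$. This forces $\Tor_i(\Gamma,\kappa(x))=0$ for $i>0$. Let $i$ be maximal with
$\Tor_i(\Gamma,-)\neq0$. This functor is left exact and nonzero on some $R_S/\mathfrak{p}$,
hence on $\kappa(\mathfrak{p})$. So $i=0$ and $\Gamma$ is flat.

Finally, (\ref{proj}) computes $R\Hom(\delta_0,\Psi(M)*\Omega)$ in two ways and gives
$F_S\Psi(M)\cong M\otimes\Gamma$ as complexes of $\Lambda$-vector spaces. This proves the last
assertion. \eop

\stmt{Lemma 7}{For $K\in\cD$ and any $S$ there is a morphism $K'\to K$ in $\cD$ that identifies
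$F_S(K')$ with $\tau_{\leq0}F_S(K)$.}

\pf Define $K_n\in\Ind\cD$ recursively. Put $K_0=K$ and $M_n=\tau_{>0}F_S(K_n)$, and let
$K_{n+1}$ be the fiber of the natural map $K_n\to\Psi(M_n)$. The map $F_S(K_n)\to F_S\Psi(M_n)$
is injective on cohomology in positive degrees, since its composite with the counit is the
truncation map. If $M_n\in D^{>n}$, then $F_S\Psi(M_n)\in D^{>n}$ by Lemma 6. The long exact
sequence then gives $\tau_{\leq0}F_S(K_{n+1})=\tau_{\leq0}F_S(K_n)$ and $M_{n+1}\in D^{>n+1}$.
By Lemma 1(iii), the object $E={}^p\tau_{\leq0}K_g$ has the required transform. It is bounded
for the perverse $t$-structure, since $\Psi(D^{\geq0})\subseteq{}^p(\Ind\cD)^{\geq-g}$.

It remains to replace $E$ by an object of $\cD$. Let $\cN\subseteq\cD$ be the kernel of $F_S$.
Call an ind-object good if it receives a morphism from an object of $\cD$ with cone in
$\Ind\cN$. Each $P={}^pH^i(E)$ is good. Indeed $F_S(P)$ is perfect, so its identity factors
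through $F_S(P')$ for some constructible subobject $P'\subseteq P$. Then $F_S(P/P')=0$ by
exactness, and $P/P'$ is a union of objects of $\cN$.

Extensions of good objects are good. To see this, let $E_1\to E'\to E_2$ be a triangle, and let
$Q_i\to E_i$ have source in $\cD$ and cone $N_i\in\Ind\cN$. The composite
$Q_2\to E_1[1]\to N_1[1]$ factors through an object $N\in\cN$. After replacing $Q_2$ by the
fiber of $Q_2\to N$, the map $Q_2\to E_1[1]$ lifts to $Q_1[1]$. The fiber of the lift maps to
$E'$ with cone in $\Ind\cN$. Hence $E$ is good. \eop

\head{Supports} The scheme $C$ has infinitely many components, so passing from $S$ to $C$ needs
a finiteness statement. Call the sets $Z(K)$ with $K\in\cD$ {\it special}. Direct sums and
convolutions show that they are stable under finite unions and intersections. Put
$$\Sigma^i(K)=\{x\in C\mid H^i(F(K)\otimes\kappa(x))\neq0\}\ .$$

For $N\in\cD$ let $\langle N\rangle$ be the thick tensor ideal it generates. As in \cite{BF}
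there is a triangle $e_N\to\delta_0\to f_N$ with $e_N\in\Ind\langle N\rangle$ and $f_N$ right
orthogonal to $\langle N\rangle$. Then $N^\vee*f_N=0$, so
\begin{equation}\label{idem}
F(e_N)_x=0\ \text{ for }x\notin Z(N)\ ,\qquad
F(f_N)\otimes\kappa(x)=0\ \text{ for }x\in Z(N)\ .
\end{equation}

For a morphism $u:V\to W$ in $\cV$ and $r\geq0$, evaluation maps and signed sums of permutations
define morphisms
$$\varepsilon_r:V^{*r}*(W^\vee)^{*r}\to\delta_0\ ,\qquad
\gamma_r:V^{*(r+1)}*(W^\vee)^{*r}\to V\ .$$
On local sections $v_b$ of $F(V)$ and $w_1,\dots,w_r$ of $F(W)^\vee$, their transforms are
$$\det\bigl(\langle w_a,uv_b\rangle\bigr)_{1\leq a,b\leq r}\qquad\text{and}\qquad
\sum_{c=0}^r(-1)^c\det\bigl(\langle w_a,uv_b\rangle\bigr)_{b\neq c}\cdot v_c\ .$$

\stmt{Lemma 8}{{\rm (i)} Let $P$ be a simple perverse sheaf. A special set containing one generic
point of $Z(P)$ contains $Z(P)$, and $Z(P)$ has pure codimension. In particular a special set
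other than $C=Z(\delta_0)$ has codimension $\geq2$.

{\rm (ii)} Descending chains of special sets are stationary.

{\rm (iii)} The loci $\{\mathrm{rank}\,F(u)<r\}$ and the sets $\Sigma^i(K)$ are special.}

\pf (i) Let $x\in Z(N)$ be a generic point of $Z(P)$. Since $F(P)_x$ has finite length,
(\ref{idem}) gives $F(f_N*P)_x=0$. So ${}^pH^0(e_N*P)\to P$ is nonzero, hence surjective. By
(\ref{idem}) and Lemma 1 we get $Z(P)\subseteq Z(N)$.

Now let $x,y$ be generic points of $Z(P)$ with $h(x)=2d$, and let $S$ contain both. Lemma 7
provides $N\in\cD$ with $F_S(N)=H^dF_S(P)$. Then $Z(N)$ contains $x$, hence $y$. So $h(y)=2d$ by
Lemma 1(ii).

(ii) By (i), a chain inside $Z(P)$ is constant or eventually lies in a special set of larger
codimension. Use Lemma 1(i) and descending induction on the codimension.

(iii) The first locus is the zero set $Z$ of $F(\varepsilon_r)$. Let $N$ be the $(g+1)$-th
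convolution power of the fiber of $\varepsilon_r$. Outside $Z$ the complex $F(N)$ is a vector
bundle in degree $0$. At each point of $Z$ we have $H^{g+1}F(N)\neq0$, whereas
$F({}^p\tau_{\leq0}N)\in D^{\leq g}$. Hence $Z=Z({}^p\tau_{>0}N)$. Taking $u=id_V$ and using (i),
we see that $F(V)$ has constant rank. So if $V^\bullet$ represents $K$, then $\Sigma^i(K)$ is a
finite union of intersections of such loci for two consecutive differentials. \eop

\stmt{Lemma 9}{For $K\in\cD$ there is a morphism $V\to K$ with $V\in\cV$ that is surjective on
$H^0F$.}

\pf Fix $S$. Take $K'\to K$ as in Lemma 7, with cone $K''$. Write each of the finitely many
nonempty sets $\Sigma^i(K')$ and $\Sigma^i(K'')$ as a finite union of sets $Z(P)$ with $P$
simple. Remove from $C$ those $Z(P)$ that miss $S$, and call the rest $U$. Then $U\supseteq S$,
and $F(K')\in D^{\leq0}$ on $U$.

A perfect complex $M$ on a regular scheme lies in $D^{\geq1}$ if and only if
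$M\otimes\kappa(x)\in D^{\geq1-h(x)}$ for all $x$. This follows from the Koszul resolution of
$\kappa(x)$, applied for the converse at an associated point of the lowest cohomology sheaf. For
$F(K'')$ the condition says that $\Sigma^{1-n}(K'')$ has codimension $\geq n$ for all $n$. It
holds on $S$, hence on $U$, because each $Z(P)$ has pure codimension. So
$H^0F(K')\to H^0F(K)$ is surjective on $U$.

Represent $K'$ by $V^\bullet$. Let $u:V^0\to V^1$ be the differential and $r$ the maximal rank
of $F(u)$ on $C$. By Lemma 8 this rank is attained on a dense set. On $U$ the complex
$F(V^\bullet)$ is exact in positive degrees, so there the rank of $F(u)$ is locally constant,
hence equal to $r$. The minors of size $r+1$ of $F(u)$ vanish on the reduced scheme $C$. Thus
$F(u\gamma_r)=0$, and $u\gamma_r=0$ by faithfulness. By Cramer's rule $F(\gamma_r)$ maps onto
the kernel of $F(u)$ over $U$. So $\gamma_r$ defines a morphism from a strict multiplier to $K$
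that is surjective on $H^0F$ over $U$. By Lemma 8(ii) finitely many such $U$ cover $C$. Take the
direct sum of the corresponding morphisms. \eop

\head{A second $t$-structure} We can now truncate on all of $C$ at once.

\stmt{Lemma 10}{The conditions $F(K)\in D^{\leq0}$ and $F(K)\in D^{\geq0}$ define a bounded
$t$-structure on $\cD$. On its heart $\cA$ the functor $F$ is exact and faithful, and every
object of $\cA$ is a quotient of an object of $\cV$.}

\pf Given $K$, use Lemma 9 to kill $H^0F,H^{-1}F,\dots,H^{1-g}F$ in turn, by forming cones of
morphisms from shifted strict multipliers. This gives $K\to N$, an isomorphism on $H^iF$ for
$i>0$, with $H^iF(N)=0$ for $-g<i\leq0$. By Lemma 1(iii) the transform of
$K\to{}^p\tau_{>-g}N$ is the map $F(K)\to\tau_{>0}F(K)$. So truncation triangles exist.

Let $\varphi:K_1\to K_2$ be given with $F(K_1)\in D^{\leq0}$ and $F(K_2)\in D^{>0}$. Let $K'$ be
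a truncation to degrees $\leq0$ of the fiber of $\varphi$. Then $K'\to K_1$ is an isomorphism by
Lemma 2, so $\varphi=0$. The remaining assertions follow from Lemmas 2 and 9. \eop

\medskip
We write ${}^cH^i$ for the cohomology functors of this $t$-structure.

\head{Proof of (a) and (b)} Over a fixed $S$ we follow the reconstruction method of Deligne
\cite{De} and Sch\"appi \cite{Scha}. Put $\omega=F_S$, and let $\cA_S$ be the Serre quotient of
$\cA$ by the kernel of $\omega$. It is noetherian, since $\omega$ is exact and faithful on it.
Consider the category of pairs $(V,c)$ with $V\in\cV$ and $c\in\omega(V)$. It has products, and
by Lemma 10 every object of $\cA$, in particular every kernel, is covered by a strict
multiplier. So this category is cofiltered, and
$$\omega(N)=\varinjlim_{(V,c)}\Hom(V,N)\ .$$
This formula holds both in $\cA$ and in $\Ind\cA_S$. By \cite[6.6]{De}, the restriction
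$\cG|_S$ of $\cG$ to $S\times S$ is the spectrum of the coend
$$O_S=\int^{V\in\cV}\omega(V)^\vee\otimes_\Lambda\omega(V)
=\varinjlim_{(V,c)}\omega(V)^\vee\ .$$
This is a filtered colimit of projective modules. So one projection $\cG\to C$ is flat, and by
inversion so is the other. The identity section shows that both are surjective.

The functor $\omega$ from $\Ind\cA_S$ to $R_S$-modules is exact and faithful. Its right adjoint
$\rho$ satisfies
$$\omega\rho(M)=\varinjlim_{(V,c)}\Hom_{R_S}(\omega(V),M)=O_S\otimes_{R_S}M\ .$$
By the Barr--Beck theorem $\Ind\cA_S$ is the category of $O_S$-comodules. Hence $\cA_S$ is the
category of coherent $\cG|_S$-equivariant sheaves on $S$.

For $N\in\cA$ put $N^*={}^cH^0(N^\vee)$. Its transform is the dual sheaf of $F(N)$. So the
natural map $N\to N^{**}$ is an isomorphism exactly when $F(N)$ is reflexive, and we then call
$N$ reflexive. By Lemma 8(i), a morphism of $\cA$ that is invertible in $\cA_S$ has kernel and
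cokernel supported in codimension $\geq2$. It therefore induces an isomorphism of double duals.
Thus $N\mapsto N^{**}$ factors through $\cA_S$. It provides a quasi-inverse to the functor from
the reflexive objects of $\cA$ to the objects $N\in\cA_S$ with $\omega(N)$ reflexive.

So for every $S$, the reflexive objects of $\cA$ are equivalent to the reflexive
$\cG|_S$-equivariant coherent sheaves on $S$. An equivariant sheaf on $C$ is a compatible system
of equivariant sheaves on all $S$. Hence the same equivalence holds with $C$ in place of $S$. By
Lemma 3 the vector bundles correspond to $\cV$, and exact sequences correspond by the remark
after that lemma. This proves (a). Lemma 4 now gives the equivalence in (b), and Lemmas 1 and 2,
applied to $K$ and $K^\vee$, give the description of perverse sheaves. \eop

\head{Cosets} Fix $d\geq0$. Consider the objects $K\in\cD$ for which $Z(K)$ has codimension
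$\geq2d$, and call $K$ {\it small} if the codimension is $>2d$. Both $t$-structures descend to
the Verdier quotient by the small objects, and the new hearts are the Serre quotients of the old
ones. On this quotient the localizations of $F$ at the points of codimension $2d$ are jointly
conservative. By Lemma 1(ii) the two $t$-structures therefore agree there up to the shift by
$d$. Let $\cQ_d$ be their common heart. Its simple objects are the simple perverse sheaves $P$
with $\mathrm{codim}\,Z(P)=2d$, and they have endomorphism ring $\Lambda$.

Over $\mathbb{C}$, with coefficients of characteristic zero, the next lemma is contained in
\cite{Schn} and \cite{W3}. See \cite{W2} and \cite{EK} for arithmetic sheaves. We need it
without these restrictions.

\stmt{Lemma 11}{For a simple perverse sheaf $P$ the set $Z(P)$ is a coset. The special sets are
exactly the finite unions of cosets.}

\pf By (\ref{funct}) cosets are special, so only the first assertion needs proof. We use
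induction on $g$. Let $Z=Z(P)$ have codimension $2d$. We may assume $d>0$ and, after twisting,
that $Z$ contains the trivial character. Let $S=\Spec R$ be the neutral component and
$\fm\subset R$ the ideal of that character.

There are subobjects $I\subseteq\delta_0$ in $\cA$ with $Z(\delta_0/I)=Z$, for instance the
kernel of $\delta_0\to{}^cH^0(P*P^\vee)$. Choose one for which the ideal $\fa=F_S(I)$ is maximal
among those that occur, and put $E=\delta_0/I$. By maximality and Lemma 8(i), a subobject of $E$
either vanishes on $S$ and is small, or has a small quotient. Hence $E$ is simple in $\cQ_d$,
and its small subobjects vanish on $S$. Let $P_0$ be the simple perverse sheaf corresponding to
$E$. Then $Z(P_0)=Z$.

\medskip\noindent
{\it Step 1: $P_0$ is a constituent of $[l]_*P_0$.} Put $R_n=R/\fm^n$, and let ${\cal L}_n$ be
the local system given by the tautological character $\pi_l\to R_n^\times$. Under $F$,
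tensoring with ${\cal L}_n$ becomes base change along the comultiplication
$\mu:R\to R\otimes_\Lambda R_n$. This map is flat, since it extends to an $R_n$-linear
automorphism of $R\otimes_\Lambda R_n$. So $I\otimes{\cal L}_n$ is a subobject of
$\delta_0\otimes R_n$ in $\cA$, and its transform on $S$ is the ideal generated by $\mu(\fa)$.
Let $N$ be its image in $E\otimes R_n$. As $E$ is simple in $\cQ_d$ with endomorphism ring
$\Lambda$, there is a subspace $J_n\subseteq R_n$ with $N=E\otimes J_n$ in $\cQ_d$. The image of
$N$ in $E\otimes(R_n/J_n)$ is small, so it vanishes on $S$. This means
\begin{equation}\label{jet}
\mu(\fa)\ \subseteq\ \fa\otimes R_n+R\otimes J_n\ .
\end{equation}

Let $x$ be a generic point of $Z\cap S$. Localizing at $x$ shows that $\kappa(x)\otimes J_n$ is
the ideal generated by $\mu(\fa)$ in $\kappa(x)\otimes R_n$. So the $J_n$ are the reductions of
an ideal $J$ of $\hat R=\Lambda[[t_1,\dots,t_{2g}]]$. Moreover $J$ generates the same ideal as
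$\fa R_x$ does under the local homomorphism $R_x\to\kappa(x)[[t_1,\dots,t_{2g}]]$ induced by
$\mu$. Up to radical, $\fa R_x$ is generated by $2d$ elements. Hence $\dim\hat R/J\geq2g-2d$.

Let $\nu\in C(R_n/J_n)$ be the tautological character. By (\ref{jet}), multiplication by $\nu$
preserves the $R_n/J_n$-valued points of $\Spec R/\fa$. Starting from the trivial character, we
find that $\nu$ and $\nu^l$ are such points, for every $n$. Thus $\fa+\sigma(\fa)\subseteq J$,
where $\sigma:R\to R$ is the finite flat map induced by multiplication by $l$ on $\pi_l$. By
(\ref{funct}) the functor $[l]_*$ is exact on $\cA$ and acts on $\cQ_d$, and
$F_S([l]_*I)=\sigma(\fa)R$. The dimension bound now says that $\delta_0/(I+[l]_*I)$ is not small.
It is a common quotient of $E$ and $[l]_*E$, which proves the claim.

\medskip\noindent
{\it Step 2: the group $A=\{a\in X(k)\mid P_0*\delta_a\cong P_0\}$ is infinite.} The annihilator
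$\mathfrak{b}$ of the cohomology of $F_S(P_0)$ satisfies $0\neq\mathfrak{b}\subseteq\fm$. An
isomorphism $[l]_*P_0\cong P_0$ would give $\mathfrak{b}=\sigma(\mathfrak{b})R$, hence
$\mathfrak{b}\subseteq\bigcap_n\sigma^n(\fm)R=0$. So $[l]_*P_0$ has length at least two, and
Step 1 shows inductively that $[l^n]_*P_0$ has length $>n$. On the other hand
$$[l^n]^*[l^n]_*P_0=\bigoplus_{a\in X[l^n]}P_0*\delta_a\ .$$
The pullback of each constituent of $[l^n]_*P_0$ is a nonzero sum of such translates. It is
invariant under $X[l^n]$, so it contains $P_0$. Hence $|A\cap X[l^n]|>n$.

\medskip\noindent
{\it Step 3: $P_0$ descends to a quotient of $X$.} The dual of the stalk
${\cal H}^i(P_0*P_0^\vee)_a$ is $\Hom(P_0,P_0*\delta_a[-i])$. So the ordinary cohomology sheaves
${\cal H}^i$ vanish for $i>0$, and ${\cal H}^0$ has stalks of dimension one on $A$ and zero
elsewhere. Thus $A$ is constructible, hence closed. Its identity component $B$ is an abelian
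subvariety of dimension $b>0$. The sheaf ${\cal H}^0|_B$ is translation-invariant, hence a local
system of rank one. It extends to $X$, since $\pi_1(B)$ is a direct factor of $\pi_1(X)$. After
twisting $P_0$ it is constant.

We obtain a nonzero morphism $P_0*P_0^\vee\to\Lambda_B$, and so a nonzero morphism
$P_0\to P_0*\Lambda_B=q^*q_*P_0$ for $q:X\to X/B$. By \cite[4.2.4]{BBD} the target lies in
${}^p\cD^{\geq0}$, so $P_0$ embeds into $q^*({}^pH^{-b}q_*P_0)[b]$. By \cite[4.2.6]{BBD} we get
$P_0=q^*Q[b]$ with $Q$ simple. Now (\ref{funct}) and the induction hypothesis show that $Z$ is a
coset. \eop

\head{Proof of (c)} By Lemmas 8(ii) and 11, each $x\in C$ lies in a smallest special set, and
this set is a coset. By (b) special sets are $\cG$-invariant, so the coset depends only on the
orbit of $x$. After twisting, suppose that it is $C(Y)$ for $q:X\to Y=X/B$.

We first show that $\cG(X)$ restricts to $\cG(Y)$ on $C(Y)$. For $y\in C(T)$ the underived
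functor $y^*F$ on $\cA$ is right exact, and it is a tensor functor for the product
${}^cH^0(-*-)$. By Lemma 10, a tensor isomorphism between two such functors extends uniquely
from $\cV$ to $\cA$. If $y$ maps to $C(Y)$, then by (\ref{funct}) the functor $y^*F$ is the
composite of the tensor functor ${}^cH^0q_*:\cA(X)\to\cA(Y)$ with its analogue on $Y$. The
functor ${}^cH^0q_*$ has the right adjoint $q^!$. For $Q\in\cA(Y)$ the complex $q_*q^!Q$ is an
iterated extension of the $Q\otimes H_i(B)[i]$, so ${}^cH^0(q_*q^!Q)=Q$. Thus ${}^cH^0q_*$ is a
localization, and composition with it is bijective on tensor isomorphisms. This proves the claim.

So we may assume $Y=X$. Then $x$ lies in no special set other than $C$, in particular in no
$\Sigma^i(P)$ with $P$ perverse and $i\neq0$. Hence $x^*F$ is exact on $\Perv(X)$. It kills $P$
exactly when $Z(P)\neq C$. This means that $P$ is negligible, because the generic rank of $F(P)$
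on the neutral component is the Euler characteristic. So $x^*F$ is a fiber functor on the rigid
abelian tensor category $\cQ_0$ of perverse sheaves modulo negligible ones. As $\cQ_0$ is also a
Serre quotient of $\cA$, the arrows of $\cG$ between two such points are the isomorphisms
between their fiber functors on $\cQ_0$. This identifies the isotropy groups. Any two fiber
functors become isomorphic over a field extension \cite[1.13]{De}, so these points form a single
orbit. \eop

\head{Proof of the corollary} Lemma 2 extends to $\Ind\cD$. Indeed an ind-object with zero
transform has no perverse cohomology, by Lemmas 1 and 2. It is then zero, because
$\Hom(P,Q[i])=0$ for perverse $P,Q$ and $i\notin[0,2g]$.

Let $\cal I$ be a thick tensor ideal and $W$ the union of the $Z(N)$ for $N\in\cal I$. By
Lemma 11 it is a union of cosets. If $Z(K)\subseteq W$, then Lemmas 1(i) and 8(i) give a single
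$N\in\cal I$ with $Z(K)\subseteq Z(N)$. By (\ref{idem}) all fibers of $F(f_N*K)$ vanish. So
$F(f_N*K)=0$, and $f_N*K=0$. Thus $K=e_N*K$ is a compact object of $\Ind\langle N\rangle$, and
$K\in\cal I$. This proves surjectivity. Injectivity holds because every coset is special. \eop

\head{Multipliers} The theorem of \cite{W1} is recovered as follows. Let $P$ be simple and
negligible. After twisting, $Z(P)=C(X/B)$ with $d=\dim B>0$. By Lemma 1(ii) and (\ref{funct}) we
have ${}^pH^d(q_*P)\neq0$, so by adjunction $P$ is pulled back from $X/B$. Then
${}^pH^d(P*\Lambda_B[d])=P$, and $P$ is a multiplier only if it is translation-invariant. Hence
$\overline M(X)$ is a full tensor subcategory of $\cQ_0$, closed under subobjects. Its Tannaka
group, for the fiber functor at a generic point of $C$, is a quotient of the isotropy group of
that point.

\head{Limits of the statement} For $g>0$ the groupoid in (b) cannot be replaced by a group or a
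supergroup, since two nonisomorphic local systems of rank one have convolution zero. Nor does
(b) extend to any connected commutative algebraic group $G$ that is not proper. All objects of
$D^b(\Rep(\cG))$ are dualizable. If $\Lambda_G$ is dualizable for the convolution $*_!$ with
compact supports, then $\Lambda_G*_!\Lambda_G\cong\Lambda_G*_*\Lambda_G$. This gives
$H^0_c(G,\Lambda)\neq0$, so $G$ is an abelian variety.

\begin{thebibliography}{Schn}
\bibitem[AB]{AB} D. Arinkin, R. Bezrukavnikov, Perverse coherent sheaves, Mosc. Math. J. 10 (2010).
\bibitem[AJS]{AJS} L. Alonso Tarr\'{\i}o, A. Jerem\'{\i}as L\'opez, M. Saor\'{\i}n, Compactly
generated $t$-structures on the derived category of a Noetherian ring, J. Algebra 324 (2010).
\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, P. Deligne, Faisceaux pervers, Ast\'erisque 100 (1982).
\bibitem[Be]{Be} A. Beilinson, On the derived category of perverse sheaves, Lecture Notes in
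Math. 1289 (1987).
\bibitem[BF]{BF} P. Balmer, G. Favi, Generalized tensor idempotents and the telescope conjecture,
Proc. London Math. Soc. 102 (2011).
\bibitem[BSS]{BSS} B. Bhatt, C. Schnell, P. Scholze, Vanishing theorems for perverse sheaves on
abelian varieties, revisited, Selecta Math. 24 (2018).
\bibitem[De]{De} P. Deligne, Cat\'egories tannakiennes, The Grothendieck Festschrift II (1990).
\bibitem[EK]{EK} H. Esnault, M. Kerz, \'Etale cohomology of rank one $\ell$-adic local systems in
positive characteristic, Selecta Math. 27 (2021).
\bibitem[FFK]{FFK} A. Forey, J. Fres\'an, E. Kowalski, Arithmetic Fourier transforms over finite
fields, arXiv:2109.11961.
\bibitem[GL]{GL} O. Gabber, F. Loeser, Faisceaux pervers $\ell$-adiques sur un tore, Duke Math. J.
83 (1996).
\bibitem[Kas]{Kas} M. Kashiwara, $t$-structures on the derived categories of holonomic
$D$-modules and coherent $\cO$-modules, Mosc. Math. J. 4 (2004).
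\bibitem[Kat]{Kat} N. Katz, Rigid local systems, Ann. of Math. Studies 139 (1996).
\bibitem[Ke]{Ke} B. Keller, Derived categories and their uses, Handbook of Algebra 1 (1996).
\bibitem[Kr]{Kr} T. Kr\"amer, Perverse sheaves on semiabelian varieties, arXiv:1309.4726.
\bibitem[KW]{KW} T. Kr\"amer, R. Weissauer, Vanishing theorems for constructible sheaves on
abelian varieties, J. Algebraic Geom. 24 (2015).
\bibitem[RS]{RS} A. Roy Choudhury, K. V. Shuddhodan, Artin vanishing along the $\ell$-adic tower
of an abelian variety, arXiv:2609.35404.
\bibitem[Scha]{Scha} D. Sch\"appi, A characterization of categories of coherent sheaves of certain
algebraic stacks, preprint (2012).
\bibitem[Schn]{Schn} C. Schnell, Holonomic $D$-modules on abelian varieties, Publ. Math. IH\'ES
121 (2015).
\bibitem[SGA]{SGA} P. Deligne, Cohomologie \'etale (SGA $4\frac12$), Lecture Notes in Math. 569 (1977).
\bibitem[W1]{W1} R. Weissauer, Tannakian categories attached to abelian varieties, arXiv preprint (2007).
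\bibitem[W2]{W2} R. Weissauer, Vanishing theorems for constructible sheaves on abelian varieties
over finite fields, Math. Ann. 365 (2016).
\bibitem[W3]{W3} R. Weissauer, Degenerate perverse sheaves on abelian varieties, arXiv:1204.2247.
\end{thebibliography}

\end{document}
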